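\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eb}{\overline{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DA}{\mathcal{D}(A)}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}_1}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\oG}{\overline{\Gamma}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Optimal Control of Stochastic Evolution Systems with Infinite-Dimensional Controlled Noise:\\ An Evans--Krylov Theorem in Hilbert Spaces}
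\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The fully nonlinear Hamilton--Jacobi--Bellman (HJB) equation is studied for a stochastic evolution system in a Hilbert space, with an unbounded linear operator and a control acting on infinitely many noise directions. The diffusion is assumed to be uniformly nondegenerate relative to a fixed Hilbert--Schmidt operator. For $C^{1,1}$ coefficients compatible with the unbounded operator, and for Lipschitz semiconvex rewards, the value function is proved to be the unique classical solution. In particular, its Hessian along the noise is of trace class and is continuous in the trace norm. This is an infinite-dimensional form of the Evans--Krylov theorem. The Krylov--Safonov estimate, which depends on the dimension, is replaced by a dimension-free energy estimate for the Taylor remainder along optimal trajectories. The result covers Pucci's equation in a Hilbert space, and heat and wave equations with controlled space-time white noise.
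\end{abstract}

\section{Introduction}

Let $H$ and $\Xi$ be real separable Hilbert spaces, with $\dim\Xi=\infty$, and let $W$ be a cylindrical Wiener process in $\Xi$, equipped with its augmented filtration. Fix $T>0$ and a Polish space $U$. We write $\mathcal U[t,T]$ for the set of $U$-valued progressively measurable processes on $[t,T]$. Given the generator $A$ of a $C_0$ semigroup on $H$, consider the controlled stochastic evolution equation
\begin{equation}\label{state}
\begin{cases}
dX(s)=[AX(s)+F(s,X(s),u(s))]\,ds+BS(s,X(s),u(s))\,dW(s),\quad s\in(t,T];\\
X(t)=x\in H.
\end{cases}
\end{equation}
Here $B:\Xi\to H$ is a fixed Hilbert--Schmidt operator, and $S$ takes values in a bounded set of operators on $\Xi$, with $SS^*\ge\lambda I$ for some $\lambda>0$. Thus the covariance of the noise lies between two positive multiples of $BB^*$. In infinite dimensions a trace class covariance cannot dominate a positive multiple of the identity, and this is the natural form of uniform parabolicity.

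The reward and the value function are
\begin{equation}\label{value}
J(t,x;u):=\E\Big[\int_t^Tq(s,X(s),u(s))\,ds+\phi(X(T))\Big],\qquad V(t,x):=\sup_{u\in\mathcal U[t,T]}J(t,x;u).
\end{equation}
Dynamic programming leads formally to the HJB equation
\begin{equation}\label{hjb}
\begin{cases}
\partial_tV+\la Ax,\nabla V\ra+\bH(t,x,\nabla V,B^*\nabla^2V\,B)=0,\quad t\in[0,T);\\
V(T,\cdot)=\phi,
\end{cases}
\end{equation}
with
\[
\bH(t,x,p,\Gamma):=\sup_{u\in U}\Big\{\la F(t,x,u),p\ra+\frac12\Tr\big[(SS^*)(t,x,u)\Gamma\big]+q(t,x,u)\Big\}.
\]

The theory of \eqref{hjb} has so far been a theory of weak solutions. Viscosity solutions are due to Lions \cite{lio1,lio3} when $A$ is bounded, and to \'Swi\c{e}ch \cite{swi} in general; see the monograph of Fabbri et al.\ \cite{fgs}. Tang and Zhou \cite{tz,tz2} freed the uniqueness theorem from the weak continuity hypotheses of the earlier theory, and extended it to path-dependent systems. They also showed that a smooth viscosity solution is a classical one. Whether the viscosity solution is smooth is a separate question. It matters for control: when the noise is controlled, the maximizer in $\bH$ is a function of the Hessian.

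In Euclidean spaces this question was settled in two stages. Bounds on the second derivatives came first; see Krylov \cite{kry80}. Their continuity is the theorem of Evans \cite{ev82} and Krylov \cite{kry82}. Its proofs, including the short one of Caffarelli and Silvestre \cite{cs}, rest on the weak Harnack inequality of Krylov and Safonov \cite{ks}.

In Hilbert spaces, regular solutions are well understood for linear and semilinear equations; see Gross \cite{gross}, Da Prato and Zabczyk \cite{dz}, and \cite[Chapters 4--6]{fgs}. For fully nonlinear equations, Lions \cite{lio1} obtained semiconcavity, and $C^{1,1}$ regularity along a subspace of nondegeneracy. \'Swi\c{e}ch and Teixeira \cite{st} bounded the second derivatives along the noise for obstacle problems. De Feo et al.\ \cite{dsw} proved $C^{1,1}$ regularity for unbounded systems under convexity or comparison hypotheses, and partial $C^{1,\alpha}$ regularity for delay systems is given in \cite{dfs}. None of these results goes beyond the first stage. To our knowledge, no analogue of the Evans--Krylov theorem has been available for infinite-dimensional controlled noise, even for $A=0$ and constant coefficients. The finite-dimensional theorem does not pass to the limit, because its exponent and constant depend on the dimension.

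In this paper we carry out the second stage. Our main results, Theorems \ref{thm:exist} and \ref{thm:unique}, state that under Assumption \ref{hyp} below,
\begin{quote}
\emph{$V$ is the unique classical solution of \eqref{hjb} on $[0,T)\times\DA$. Its Hessian along the noise exists at every point of this set, and is continuous in the trace norm.}
\end{quote}
The ellipticity ratio is arbitrary, and no rate of decay is imposed on the singular values of $B$. Derivatives have to be taken along the noise, since even the linear heat semigroup does not regularize in the other directions.

The proof is carried out on smooth finite-dimensional approximations $v$ of $V$, and has three ingredients. We describe them for constant coefficients and $A=0$, with $X$ denoting the optimal diffusion of $v$.

(a) For every shift $k$, the Taylor remainder $v(\cdot+k)-v-\la\nabla v,k\ra$ is a supermartingale along $X$. For $k$ in the range of $B$ it is of second order in $k$, and therefore so is its martingale part. The integrand of that martingale is
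\[
S^*B^*\big[\nabla v(X+k)-\nabla v(X)-\nabla^2v(X)k\big].
\]
Hence, at most points of an optimal trajectory, the second-order expansion of $v$ is accurate on a scale which does not depend on the dimension. This takes the place of the weak Harnack inequality.

(b) The Hessian of $v$ is itself a supermartingale along $X$, and is bounded in the trace norm. Its averages therefore stabilize as the time scale shrinks. Together with (a), this shows that the limiting values of the Hessian on the initial parts of optimal trajectories give paraboloids which touch $V$ from below and solve \eqref{hjb} exactly.

(c) A nondegenerate Gaussian measure detects the difference of two such paraboloids, so there is only one. The equation then turns the resulting lower bound on the Hessian into convergence in the trace norm.

The supermartingale property of the Hessian, and the use of the equation to pass from one-sided to two-sided control, are the ideas of Evans and Krylov. The estimates of Section 3 follow Krylov's probabilistic method \cite{kry80}, and are close to the adjoint equations of Peng \cite{peng} and to the nonlinear adjoint method of Evans \cite{ev10}. What we add is the estimate in (a) and the arguments in (b) and (c).

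We obtain continuity of the Hessian, and do not claim a H\"older modulus. When $A$ is unbounded, we require the coefficients to take values in $\DA$, or equivalently to be regular in a weaker norm (Remark \ref{rem:weak}). This requirement is void for bounded $A$.

The paper is organized as follows. Section 2 contains the assumptions, the notion of classical solution and an It\^o formula. In Section 3 we construct the approximations and estimate them independently of the dimension. Section 4 proves the expansion described in (a). Existence of a classical solution is proved in Section 5. Uniqueness and examples are given in Section 6.

\section{Preliminaries}

\subsection{Assumptions and classical solutions}

The operator, Hilbert--Schmidt and trace norms are denoted by $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$, and $L_2$ stands for a space of Hilbert--Schmidt operators. Let $\cS$ be the separable Banach space of self-adjoint trace class operators on $\Xi$. For $\Gamma\in\cS$, with positive and negative parts $\Gamma^\pm$, we have
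\begin{equation}\label{neg}
\|\Gamma\|_1=\Tr\Gamma+2\Tr\Gamma^-,\qquad \Tr\Gamma^-=\sup\Big\{-\sum_i\la\Gamma f_i,f_i\ra\Big\},
\end{equation}
the supremum being over finite orthonormal systems. In particular $\Gamma\mapsto\Tr\Gamma^-$ is subadditive. The letter $\Pi$ always denotes an orthogonal projection of finite rank in $\Xi$, and $\Pi^\perp:=I-\Pi$. We write $\Pi\uparrow I$ for a limit along an increasing sequence converging strongly to $I$.

\begin{assumption}\label{hyp}
There are constants $\omega\ge0$, $L\ge1$ and $\lambda>0$ such that the following hold.
\begin{description}
\item[(i)] $\|e^{tA}\|\le e^{\omega t}$ for $t\ge0$. Put $\mu:=\omega+1$ and $R:=(\mu-A)^{-1}$, and give $\DA$ the Hilbert norm $|x|_A:=|(\mu-A)x|$. We assume $B\in L_2(\Xi,\DA)$, and denote by $E$ the closure of $B\Xi$ in $H$.
\item[(ii)] The maps $F$, $S$ and $q$, from $[0,T]\times H\times U$ into $\DA$, $L(\Xi)$ and $\R$, are $L$-Lipschitz in $(t,x)$. The maps $F$, $q$ and $S^*\zeta$, $\zeta\in\Xi$, are continuous in $u$. The values of $F$ lie in a compact convex subset $\cK$ of $\DA$ with $\cK\subset E$, and
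\[
\lambda I\le SS^*\le L^2I,\qquad |q(t,0,u)|\le L.
\]
\item[(iii)] With $\Delta_k^2g(x):=g(x+k)+g(x-k)-2g(x)$, for all $t,u$ and $k\in H$,
\[
|\Delta_k^2F(t,\cdot,u)|_A+\|\Delta^2_kS(t,\cdot,u)\|\le L|k|^2,\qquad \Delta^2_kq(t,\cdot,u)\ge-L|k|^2.
\]
The function $\phi:H\to\R$ is $L$-Lipschitz, and $\Delta^2_k\phi\ge-L|k|^2$.
\end{description}
\end{assumption}

Assumption \ref{hyp} is in force throughout. It is standard (see \cite[Section 5]{tz} and \cite[Chapters 1 and 2]{fgs}) that \eqref{state} has a unique mild solution, that $V$ is continuous on $[0,T]\times H$ and uniformly Lipschitz in $x$, and that for every control and every $s\in[t,T]$,
\begin{equation}\label{dpp}
V(t,x)\ge\E\Big[\int_t^sq(r,X(r),u(r))\,dr+V(s,X(s))\Big].
\end{equation}
The semigroup satisfies the bound in (i) on $\DA$ as well. So if $x\in\DA$, then $X$ has continuous paths in $\DA$, and $\sup_s|X(s)|_A$ has moments of all orders, bounded uniformly in the control.

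Set $\cO:=[0,T)\times\DA$, with the topology given by $|\cdot|_A$.

\begin{definition}\label{def:class}
Let $w\in C([0,T]\times H)$ be uniformly Lipschitz in $x$. We say $w\in C^{1,2}_B$ if the following hold at all $(t,x)\in\cO$.
\begin{description}
\item[(i)] The limit $\partial^A_tw(t,x):=\lim_{s\downarrow0}s^{-1}[w(t+s,e^{sA}x)-w(t,x)]$ exists, and $\partial_t^Aw$ is continuous on $\cO$.
\item[(ii)] The function $k\mapsto w(t,x+k)$ on $E$ has a G\^ateaux derivative $\nabla_Ew(t,x)\in E$ at $0$, and $\nabla_Ew$ is continuous from $\cO$ into $E$ with its weak topology.
\item[(iii)] The function $\zeta\mapsto w(t,x+B\zeta)$ is twice Fr\'echet differentiable on $\Xi$. Its Hessian $\nabla^2_Bw(t,x)$ at $0$ belongs to $\cS$, and $\nabla^2_Bw:\cO\to\cS$ is continuous.
\item[(iv)] $|\partial_t^Aw(t,x)|+\|\nabla_B^2w(t,x)\|_1\le C(1+|x|_A)(T-t)^{-1/2}$ for a constant $C$.
\end{description}
We call $w\in C^{1,2}_B$ a classical solution of \eqref{hjb} if $w(T,\cdot)=\phi$ and
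\[
\partial_t^Aw+\bH(t,x,\nabla_Ew,\nabla^2_Bw)=0\quad\text{at every point of }\cO.
\]
\end{definition}

For smooth $w$ we have $\partial^A_tw=\partial_tw+\la Ax,\nabla w\ra$ and $\nabla_B^2w=B^*\nabla^2w\,B$.

\subsection{An It\^o formula}

For $w\in C^{1,2}_B$, $z\in\cO$ and $u\in U$, put
\[
\ell_w(z,u):=\partial_t^Aw(z)+\la F(z,u),\nabla_Ew(z)\ra+\tfrac12\Tr[(SS^*)(z,u)\nabla^2_Bw(z)]+q(z,u).
\]

\begin{lemma}\label{lem:ito}
Let $w\in C^{1,2}_B$ with $w(T,\cdot)=\phi$. For $(t,x)\in\cO$ and $u\in\mathcal U[t,T]$,
\[
J(t,x;u)-w(t,x)=\E\int_t^T\ell_w(r,X(r),u(r))\,dr.
\]
\end{lemma}

\begin{proof}
Let $F_r$ and $S_r$ be the coefficients along $X$. Put $\zeta(s):=\int_t^s\Pi S_r\,dW(r)$ and
\[
X^\Pi(s):=e^{(s-t)A}x+\int_t^se^{(s-r)A}F_r\,dr+\int_t^se^{(s-r)A}B\,d\zeta(r).
\]
This process is continuous in $\DA$. Since $|e^{aA}y-y|\le Ca|y|_A$, for $r<r'$ we have
\[
X^\Pi(r')=e^{(r'-r)A}X^\Pi(r)+B(\zeta(r')-\zeta(r))+\int_r^{r'}F_a\,da+O((r'-r)^{3/2})\quad\text{in }L^2(\Omega;H).
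\]
Sum the increments of $w(\cdot,X^\Pi)$ over a partition of $[t,s]$, $s<T$. As $w$ is Lipschitz, the error terms contribute nothing when the mesh tends to zero. Expand each increment first along the semigroup, then to second order along $B(\zeta(r')-\zeta(r))$, and then to first order along $\int F_a\,da\in E$. The intermediate points lie in $\cO$ and approach the path uniformly. The usual proof of It\^o's formula for the finite-dimensional martingale $\zeta$ therefore applies, and gives
\[
\E w(s,X^\Pi(s))-w(t,x)=\E\int_t^s\Big\{\partial_t^Aw+\la F_r,\nabla_Ew\ra+\tfrac12\Tr[\Pi S_rS_r^*\Pi\,\nabla_B^2w]\Big\}(r,X^\Pi(r))\,dr.
\]
As $\Pi\uparrow I$, $\E\sup_r|X^\Pi(r)-X(r)|_A^2\le C\|(\mu-A)B\Pi^\perp\|_2^2\to0$. We let $\Pi\uparrow I$ and then $s\uparrow T$, using Definition \ref{def:class} (iv).
\end{proof}

\subsection{Two classical results}

\begin{lemma}\label{lem:energy}
Let $Y=Y_0-K+N$ on $[0,a]$, where $K$ is continuous, adapted and increasing, $N$ is a continuous square integrable martingale, and $K_0=N_0=0$. If $Y^*:=\sup|Y|\in L^2$, then $\E\la N\ra_a\le14\,\E(Y^*)^2$.
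\end{lemma}

\begin{proof}
By It\^o's formula and $K_a\le2Y^*+|N_a|$,
\[
\E\la N\ra_a=\E[Y_a^2-Y_0^2]+2\E\int_0^aY\,dK\le5\E(Y^*)^2+2\E[Y^*|N_a|]\le7\E(Y^*)^2+\tfrac12\E\la N\ra_a.\qedhere
\]
\end{proof}

We write $C_b^\infty$ for the smooth functions which are bounded together with all their derivatives.

\begin{lemma}\label{lem:krylov}
Let $a_i,b_i,f_i$, $i\le j$, be of class $C_b^\infty$ on $[0,T]\times\R^d$, the symmetric matrices $a_i$ being uniformly positive definite. For every terminal value in $C_b^\infty(\R^d)$, the equation
\[
\partial_tv+\frac1j\log\sum_{i\le j}\exp\Big(j\big[\tfrac12\Tr(a_i\nabla^2v)+\la b_i,\nabla v\ra+f_i\big]\Big)=0
\]
has a solution in $C_b^\infty([0,T]\times\R^d)$.
\end{lemma}

By the Gibbs variational formula this is a uniformly parabolic Bellman equation. It has a solution of class $C^{1+\alpha/2,2+\alpha}$ by \cite[Section 6.4]{kry87}, and the higher derivatives are given by the Schauder estimates. We use this lemma only to justify differentiations. None of its constants enters our estimates.

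\section{Construction of smooth approximations in finite dimensions}

\subsection{The approximating equations}

Let $H_n$ be an increasing sequence of finite-dimensional subspaces of $H$ with dense union, and let $P_n$ be the orthogonal projection onto $H_n$. Put $R_n:=P_nR|_{H_n}$. Since $A-\omega$ is dissipative, $\la R_ny,y\ra\ge|Ry|^2\ge|R_ny|^2$ for $y\in H_n$. So $R_n$ is invertible, and $A_n:=\mu-R_n^{-1}$ satisfies $\la A_nx,x\ra\le\omega|x|^2$. As $R_nP_n\to R$ strongly, the Trotter--Kato theorem \cite[Section 3.4]{pazy} gives
\begin{equation}\label{tk}
\sup_{t\le T}|e^{tA_n}P_ny-e^{tA}y|\to0,\qquad y\in H.
\end{equation}
For points of the $n$-th approximation, $|x|_A$ means $|(\mu-A_n)x|$. Define
\[
I_n:=R_nP_n(\mu-A):\DA\to H_n.
\]
Then $|I_nx|_A\le|x|_A$, and $I_nx\to x$ in $H$ uniformly on compact subsets of $\DA$. Since $\dim\Xi=\infty$, we can choose \emph{surjective} operators $B_n:\Xi\to H_n$ with $\|(\mu-A_n)(B_n-I_nB)\|_2\le1/n$. Then
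\begin{equation}\label{Bn}
\|B_n-B\|_2+\|(\mu-A_n)B_n-(\mu-A)B\|_2\to0.
\end{equation}

Next we smooth the coefficients. Let $(u_i)$ be dense in $U$. Choose $\vartheta\in C_c^\infty(\R;[0,1])$ equal to $1$ on $[0,1]$, and put $\chi_j(x):=\vartheta(|x|^2/j^2)x$. The first two derivatives of $\chi_j$ are bounded independently of $j$ and of the dimension. Restrict $I_nF$, $S$, $q$ and $\phi$ to $H_n$, and extend them in $t$ by their values at $0$ and $T$. Mollify them in $(t,x)$ at scale $1/j$, and compose the results with $\chi_j$. Call the new coefficients $F^j,S^j,q^j,\phi^j$. For a probability vector $\alpha=(\alpha_1,\dots,\alpha_j)$ and $z=(t,x)$, define
\begin{gather*}
F(z,\alpha):=\sum_i\alpha_iF^j(z,u_i),\qquad S(z,\alpha):=\big(\sqrt{\alpha_i}\,S^j(z,u_i)\big)_{i\le j}\in L(\Xi^j,\Xi),\\
q(z,\alpha):=\sum_i\alpha_iq^j(z,u_i)-\frac1j\sum_i\alpha_i\log\alpha_i.
\end{gather*}
From now on $j\ge j_0(L,\lambda)$, and \emph{$C$ denotes constants independent of $n$ and $j$}. We have $F(z,\alpha)\in I_n\cK$ and $\frac\lambda2I\le(SS^*)(z,\alpha)\le L^2I$. The first derivatives in $z$ of $F,S,q,\phi^j$, and the second derivatives in $x$ of $F,S$, are bounded by $C$. Moreover $|q|+|\phi^j|\le C(1+|x|)$, $\nabla^2q\ge-CI$ and $\nabla^2\phi^j\ge-CI$.

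Let $\bH_{n,j}$ be defined like $\bH$, with these coefficients and with the supremum taken over $\alpha$. The equation
\begin{equation}\label{hjbn}
\partial_tv+\la A_nx,\nabla v\ra+\bH_{n,j}(z,\nabla v,B_n^*\nabla^2v\,B_n)=0,\qquad v(T,\cdot)=\phi^j,
\end{equation}
takes the form in Lemma \ref{lem:krylov} after the substitution $x=e^{tA_n}y$. Indeed, $B_n$ is surjective, and the coefficients do not depend on $x$ for large $|x|$. So \eqref{hjbn} has a smooth solution $v=v_{n,j}$, whose derivatives in $x$ are bounded and whose other derivatives grow polynomially. Write
\[
p:=\nabla v,\qquad M:=\nabla^2v,\qquad\Gamma:=B_n^*MB_n\in\cS,\qquad\theta:=\partial_tv+\la A_nx,p\ra.
\]
The equation says that
\begin{equation}\label{ell}
\ell(z,\alpha):=\theta(z)+\la F(z,\alpha),p(z)\ra+\tfrac12\Tr[(SS^*)(z,\alpha)\Gamma(z)]+q(z,\alpha)\le0,
\end{equation}
with equality at the Gibbs vector $\alpha=\alpha^*(z)$. The functions $\sqrt{\alpha_i^*}$ are smooth, and Lipschitz in $x$.

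Let $Z_s=(t+s,X_s)$, $0\le s\le T-t$, be the optimal diffusion started at $z=(t,x)$:
\[
dX_s=(A_nX_s+F_s)\,ds+B_nS_s\,dW_s,\qquad X_0=x.
\]
Here $W$ is cylindrical in $\Xi^j$, and $F_s,S_s,q_s$ are the coefficients at $(Z_s,\alpha^*(Z_s))$. This is a Markov process, and we denote its space-time generator by $\cL$. Then $\cL v=-q(\cdot,\alpha^*)$, and
\begin{equation}\label{mom}
\E\sup_s|X_s|_A^2\le C(1+|x|_A^2),\qquad\E|X_s-e^{sA_n}x|_A^2\le Cs.
\end{equation}

\subsection{Estimates independent of the dimension}

\begin{lemma}\label{lem:apriori}
For $z=(t,x)\in[0,T)\times H_n$ and $0\le s\le T-t$,
\begin{gather}
|p(z)|\le C,\qquad M(z)\ge-CI,\qquad\E\int_0^{T-t}\|M(Z_r)B_n\|_2^2\,dr\le C,\label{e1}\\
|\partial_tv(z)|+|\theta(z)|+\|\Gamma(z)\|_1\le C(1+|x|_A)(T-t)^{-1/2},\label{e2}\\
|\theta(z)-\E\theta(Z_s)|\le C(1+|x|_A)\sqrt s.\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
Write $F_k$, $F_{kk}$, and so on, for derivatives in $x$ in the direction $k$, taken with $\alpha$ fixed and evaluated at $\alpha^*$. Let $\xi^k$ solve
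\[
d\xi=(A_n\xi+F_\xi)\,ds+B_nS_\xi\,dW,\qquad\xi_0=k,
\]
along $Z$. Since $\la A_n\xi,\xi\ra\le\omega|\xi|^2$,
\begin{equation}\label{flow}
\E|\xi_s^k|^4\le C|k|^4,\qquad\E|\xi^k_s-e^{sA_n}k|^2\le Cs|k|^2,\qquad\E|\xi^k_s-k|^2\le Cs|k|_A^2.
\end{equation}
For $\alpha=\alpha^*(z)$, the function $\ell(\cdot,\alpha)$ has a maximum at $z$. We use the resulting three conditions in turn. Note that $\|\Gamma\|_1\le C\|MB_n\|_2$.

\emph{Step 1.} The condition $\nabla\ell=0$ reads
\begin{equation}\label{Lp}
\cL p=-A_n^*p-\beta,\qquad\la\beta,k\ra:=\la F_k,p\ra+\Tr(S_k^*\Gamma S)+q_k.
\end{equation}
By It\^o's formula,
\begin{equation}\label{pm}
\la p(z),k\ra=\E\Big[\la p(Z_s),\xi^k_s\ra+\int_0^s\la\nabla q,\xi^k_r\ra\,dr\Big].
\end{equation}
Taking $s=T-t$ gives $|p|\le C$, and so $|\beta|\le C(1+\|\Gamma\|_1)$. The martingale part of $p(Z_s)$ is $\int MB_nS\,dW$. Applying It\^o's formula to $|p(Z_s)|^2$, we get
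\[
\frac\lambda2\,\E\int_0^{T-t}\|MB_n\|_2^2\,dr\le C+2\E\int_0^{T-t}\la A_n^*p+\beta,p\ra\,dr\le C+C\,\E\int_0^{T-t}\|MB_n\|_2\,dr.
\]
This proves the last estimate in \eqref{e1}.

\emph{Step 2.} With $G:=B_nS$, the condition $\nabla^2\ell\le0$ reads
\begin{multline*}
\cL\la Mk,k\ra+2\la Mk,A_nk+F_k\ra+2\Tr(G_k^*M_kG)+\Tr(G_k^*MG_k)\\
\le-\la F_{kk},p\ra-\Tr(S_{kk}^*\Gamma S)-q_{kk}\le C(1+\|\Gamma\|_1)|k|^2.
\end{multline*}
At $k=\xi_s$, the left-hand side is the drift of $\la M(Z_s)\xi_s,\xi_s\ra$. By Step 1, \eqref{flow} and the Cauchy--Schwarz inequality,
\begin{equation}\label{super}
\la M(z)k,k\ra\ge\E\la M(Z_s)\xi^k_s,\xi^k_s\ra-C\sqrt s\,|k|^2.
\end{equation}
Taking $s=T-t$ gives $M\ge-CI$.

\emph{Step 3.} The condition $\partial_t\ell=0$ gives $|\cL\partial_tv|\le C(1+\|\Gamma\|_1)$. Hence
\begin{equation}\label{vt}
|\partial_tv(z)-\E\partial_tv(Z_s)|\le C\sqrt s.
\end{equation}
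By the equation, $|\partial_tv|\le C(1+|x|_A+\|\Gamma\|_1)$. Averaging \eqref{vt} over $s\in[0,T-t]$ and using Step 1, we obtain the bound on $\partial_tv$ in \eqref{e2}, and thus the bound on $\theta$. By Step 2 there is $C_0$ such that
\begin{equation}\label{pos}
\widetilde\Gamma:=\Gamma+C_0B_n^*B_n\ge0.
\end{equation}
The equation gives $\frac\lambda2\Tr\widetilde\Gamma\le\Tr(SS^*\widetilde\Gamma)\le C(1+|x|+|\theta|)$, and \eqref{e2} follows.

Finally, take $k=A_nx$ in \eqref{pm}. By \eqref{mom} and \eqref{flow}, $\E|\xi_s^k-A_nX_s|\le C(1+|x|_A)\sqrt s$. Together with \eqref{vt}, this proves \eqref{e3}.
\end{proof}

For $t+2\delta\le T$, define the averaged Hessian
\[
\oG_\delta(z):=\frac1\delta\int_\delta^{2\delta}\E\,\Gamma(Z_s)\,ds.
\]

\begin{lemma}\label{lem:mono}
We have
\begin{equation}\label{mono}
\Tr\big(\Gamma(z)-\oG_\delta(z)\big)^-\le C\Big(\delta+\E\int_\delta^{2\delta}\|M(Z_s)B_n\|_2^2\,ds\Big)^{1/2}.
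\end{equation}
For fixed $\delta$, the operators $\oG_\delta(z)$ lie in a compact subset of $\cS$ independent of $n$, $j$ and $z$.
\end{lemma}

\begin{proof}
Since $M\ge-CI$, we have $\la M\xi,\xi\ra\ge\la Mk,k\ra-2|Mk||\xi-k|-C|\xi-k|^2$. Let $(f_i)$ be orthonormal in $\Xi$, and put $k_i:=B_nf_i$. Then $\sum|k_i|_A^2\le C$ and $\sum|Mk_i|^2\le\|MB_n\|_2^2$. By \eqref{super} and \eqref{flow},
\[
\sum_i\big\la(\Gamma(z)-\E\Gamma(Z_s))f_i,f_i\big\ra\ge-C\sqrt s-C\sqrt s\,\big(\E\|M(Z_s)B_n\|_2^2\big)^{1/2}.
\]
Averaging over $s\in[\delta,2\delta]$ and using \eqref{neg}, we obtain \eqref{mono}.

By \eqref{e1}, $\|\oG_\delta\|_1\le C\delta^{-1/2}$ and $\|\oG_\delta-\Pi\oG_\delta\Pi\|_1\le2\|\Pi^\perp\oG_\delta\|_1\le C\delta^{-1/2}\|B_n\Pi^\perp\|_2$. By \eqref{Bn}, $\sup_n\|B_n\Pi^\perp\|_2\to0$ as $\Pi\uparrow I$. This gives the compactness.
\end{proof}

\subsection{Convergence of the values and of the first derivatives}

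\begin{lemma}\label{lem:conv}
One can choose $j=j(n)\ge n$ so that $v_n:=v_{n,j(n)}$ and $\bH_n:=\bH_{n,j(n)}$ have the following properties. If $z_n\in[0,T]\times H_n$ converges to $z$ in $[0,T]\times H$, then $v_n(z_n)\to V(z)$. If also $p_n\to p$ weakly in $H$ and $\Gamma_n\to\Gamma$ in $\cS$, then $\bH_n(z_n,p_n,\Gamma_n)\to\bH(z,p,\Gamma)$.
\end{lemma}

\begin{proof}
Let $V^n$ be the value function on $H_n$ obtained by replacing $(A,B,F)$ in \eqref{state} with $(A_n,B_n,I_nF)$. By \eqref{tk} and \eqref{Bn},
\[
\sup_{t\le T}\Big(\sup_{y\in\cK}|e^{tA_n}I_ny-e^{tA}y|+\|e^{tA_n}B_n-e^{tA}B\|_2\Big)\to0.
\]
By Gronwall's inequality, the states started at $(t_n,x_n)$ and $(t_n,x)$ in the two problems are close in mean square, uniformly in time and in the control. As $V$ is continuous, $V^n(z_n)\to V(z)$.

Now fix $n$ and let $j\to\infty$. The Hamiltonians of \eqref{hjbn} converge locally uniformly to that of $V^n$. By \eqref{e1} and \eqref{e2}, the functions $v_{n,j}$ are uniformly Lipschitz in $x$ and locally uniformly H\"older in $t$, up to $t=T$. By the stability and uniqueness of viscosity solutions in finite dimensions \cite[Chapter 4]{yz}, $v_{n,j}\to V^n$ locally uniformly. Choose $j(n)\ge n\vee j_0$ such that $|v_{n,j(n)}-V^n|\le1/n$ for $|x|\le n$. This proves the first assertion.

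For $|x|\le n$, the value $\bH_n(z,p,\Gamma)$ differs by at most $Cj^{-1}(\log j+|p|+\|\Gamma\|_1+1)$ from
\[
\max_{i\le j}\Big\{\la I_nF(z,u_i),p\ra+\tfrac12\Tr[(SS^*)(z,u_i)\Gamma]+q(z,u_i)\Big\}.
\]
The second assertion follows, since $(u_i)$ is dense and $\la I_ny,p_n\ra\to\la y,p\ra$ uniformly in $y\in\cK$.
\end{proof}

From now on $j=j(n)$. The derivatives of $v_n$ are written $p_n$, $\theta_n$ and $\Gamma_n$, the index being dropped when it is clear. For $\hat z=(\hat t,\hat x)\in\cO$ and $z=(t,x)\in[0,T)\times H_n$, put
\[
d_n(z,\hat z):=\frac1n+|t-\hat t|+|(\mu-A_n)x-(\mu-A)\hat x|.
\]
If $d_n(z,\hat z)\to0$, then $x\to\hat x$ and $A_nx\to A\hat x$. We have $d_n((\hat t,I_n\hat x),\hat z)\to0$. By \eqref{tk} and \eqref{mom},
\begin{equation}\label{dz}
\E\,d_n(Z_s,\hat z)^2\to0\quad\text{as }d_n(z,\hat z)+s\to0.
\end{equation}

\begin{remark}\label{rem:cont}
Suppose that functions $g_n$ with values in a metric space satisfy $g_n(z)\to g(\hat z)$ as $d_n(z,\hat z)\to0$, for every $\hat z\in\cO$. Then $g$ is continuous on $\cO$. Indeed, if $\hat z_i\to\hat z$, choose $n_i$ and $z_i$ such that $d_{n_i}(z_i,\hat z_i)<1/i$ and $g_{n_i}(z_i)$ is within $1/i$ of $g(\hat z_i)$. Then $d_{n_i}(z_i,\hat z)\to0$.
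\end{remark}

\begin{lemma}\label{lem:first}
$V$ satisfies Definition \ref{def:class} (ii), and
\begin{equation}\label{semi}
V(\hat t,\hat x+k)\ge V(\hat z)+\la\nabla_EV(\hat z),k\ra-C|k|^2,\qquad\hat z\in\cO,\ k\in E.
\end{equation}
As $d_n(z,\hat z)\to0$, the projection of $p_n(z)$ onto $E$ converges weakly to $\nabla_EV(\hat z)$, and
\begin{equation}\label{pK}
\sup_{y\in\cK}\big|\la p_n(z),I_ny\ra-\la\nabla_EV(\hat z),y\ra\big|\to0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\hat p$ be a weak limit point of $p_n(z)$ as $d_n(z,\hat z)\to0$. By \eqref{e2} and Lemma \ref{lem:conv},
\[
|V(\hat t,\hat x+B\zeta)-V(\hat z)-\la\hat p,B\zeta\ra|\le C(\hat z)|\zeta|^2,\qquad|\zeta|\le1.
\]
So the projection of $\hat p$ onto $E$ does not depend on the limit point. It is the G\^ateaux derivative along $E$, since $V$ is Lipschitz and $B\Xi$ is dense in $E$. Inequality \eqref{semi} comes from $M\ge-CI$, and \eqref{pK} from the compactness of $\cK$. Weak continuity follows from Remark \ref{rem:cont}, the weak topology being metrizable on balls.
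\end{proof}

\section{Taylor expansion along optimal trajectories}

In this section we fix $\hat z=(\hat t,\hat x)\in\cO$ and write $d_n(z):=d_n(z,\hat z)$. Constants may depend on $\hat z$. For small $\delta>0$ put
\[
\tau:=\delta^{3/2},\qquad h:=\sqrt\tau,\qquad b^\delta:=(I-\sqrt\delta A)^{-1}A\hat x,\qquad\hat x_\delta:=\hat x+\tau b^\delta.
\]
Then $b^\delta\to A\hat x$ in $H$ as $\delta\to0$, and $|\tau b^\delta|_A\le C\delta\le Ch$. Define the parabolic difference quotient
\[
\rho_\delta(\zeta):=\frac1{2\tau}\Big[V(\hat t+\tau,\hat x_\delta+hB\zeta)+V(\hat t+\tau,\hat x_\delta-hB\zeta)-2V(\hat z)\Big],\qquad\zeta\in\Xi.
\]
We write $o(1)$ for a quantity, depending on $\delta$, $n$ and $z$, such that $\lim_{\delta\to0}\limsup_{d_n(z)\to0}|o(1)|=0$.

\begin{theorem}\label{thm:key}
There is a constant $C$ such that, for every fixed $\zeta\in\Xi$ and $\Pi$,
\begin{equation}\label{key}
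\rho_\delta(\zeta)\ge\theta_n(z)+\tfrac12\la\oG_\delta(z)\zeta,\zeta\ra-C\|\Pi^\perp\oG_\delta(z)\|_1^{1/2}-C\|B\Pi^\perp\|_2-o(1).
\end{equation}
\end{theorem}

\begin{proof}
Fix $T'\in(\hat t,T)$ and put $b:=I_nb^\delta$. Take $\delta$, and then $d_n(z)$, so small that $t+3\delta\le T'$, $d_n(z)\le1$ and $|b|\le|A\hat x|+1$. For a process $Y$ write
\[
\Eb\,Y_s:=\frac1\delta\int_\delta^{2\delta}\E Y_s\,ds.
\]
Constants $C_\zeta$ stay bounded when $\zeta$ stays bounded. The proof has four steps.

\emph{Step 1. The Taylor remainder is almost a supermartingale.}
For $z'=(t',x')$ with $t'+\tau\le T'$, and for $\zeta\in\Xi$, put $z'':=(t'+\tau,x'+\tau b+hB_n\zeta)$ and
\[
D^\zeta(z'):=\frac1\tau\big[v(z'')-v(z')-h\la p(z'),B_n\zeta\ra\big],\qquad f^\zeta:=D^\zeta-D^0-\tfrac12\la\Gamma\zeta,\zeta\ra.
\]
To estimate $D^\zeta$, move from $z'$ first by $hB_n\zeta$, then by $\tau b$, and then in time, and use \eqref{e1} and \eqref{e2}. The Hessian of $f^\zeta(z')$ in $\zeta$ is $\Gamma(z'')-\Gamma(z')$, so its gradient is bounded by interpolation. In this way
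\begin{equation}\label{size}
|D^\zeta(z')|+|f^\zeta(z')|+|\nabla_\zeta f^\zeta(z')|\le C(1+|x'|_A)(1+|\zeta|)^3.
\end{equation}

Let $\alpha=\alpha^*(z')$. The generator $\cL$, applied to $z'\mapsto v(z'')$, involves the derivatives of $v$ at $z''$ and the coefficients at $(z',\alpha)$. We have $\tau+|\tau b+hB_n\zeta|_A\le C_\zeta h$. So replacing these coefficients, including $A_nx'$, by their values at $(z'',\alpha)$ costs at most $C_\zeta h(1+|x'|_A)$. Since $\ell(z'',\alpha)\le0$,
\[
\cL[v(z'')]\le-q(z',\alpha)+C_\zeta h(1+|x'|_A)=\cL v(z')+C_\zeta h(1+|x'|_A).
\]
By \eqref{Lp} and \eqref{e2}, $|\cL\la p,B_n\zeta\ra|\le C_\zeta(1+|x'|_A)$. Hence $\cL D^\zeta\le C_\zeta h^{-1}(1+|x'|_A)$, and
\[
Y_s:=D^\zeta(Z_s)-C_\zeta h^{-1}\int_0^s(1+|X_r|_A)\,dr,\qquad0\le s\le2\delta,
\]
is a supermartingale. As $\delta/h=\delta^{1/4}$, we obtain $\E\sup_s|Y_s|^2\le C_\zeta$ and
\begin{equation}\label{back}
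D^\zeta(z)\ge\Eb D^\zeta(Z_s)-C_\zeta\delta^{1/4}.
\end{equation}

\emph{Step 2. The energy estimate.}
Differentiating the definitions, we find the identity
\begin{equation}\label{identity}
hB_n^*\nabla_{x'}D^\zeta(z')=h^{-1}B_n^*\big(p(z'')-p(z')\big)-\Gamma(z')\zeta=\nabla_\zeta f^\zeta(z').
\end{equation}
The martingale part of $Y$ has quadratic variation $\int|S_s^*B_n^*\nabla D^\zeta(Z_s)|^2ds$. By Lemma \ref{lem:energy} and \eqref{identity},
\[
\frac\lambda{2\tau}\,\E\int_0^{2\delta}|\nabla_\zeta f^\zeta(Z_s)|^2\,ds\le C_\zeta,\quad\text{and so}\quad\Eb|\nabla_\zeta f^\zeta(Z_s)|\le C_\zeta\delta^{1/4}.
\]
Since $f^0=0$, integration along the segment from $0$ to $\zeta$ gives
\begin{equation}\label{taylor}
\Eb|f^\zeta(Z_s)|\le C_\zeta\delta^{1/4}.
\end{equation}
Combining this with \eqref{back},
\begin{equation}\label{space}
D^\zeta(z)\ge\Eb D^0(Z_s)+\tfrac12\la\oG_\delta(z)\zeta,\zeta\ra-C_\zeta\delta^{1/4}.
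\end{equation}

\emph{Step 3. The increment in time.}
We bound $\Eb D^0(Z_s)$ from below. For $s\in[\delta,2\delta]$, split the next increment of $X$ as $X_{s+\tau}-X_s=\tau b+hB_n\zeta_s+k_s$, where
\[
\zeta_s:=\frac1h\int_s^{s+\tau}\Pi S_r\,dW_r,\qquad k_s:=\int_s^{s+\tau}(A_nX_r-b+F_r)\,dr+N_{s+\tau},
\]
and $N_r:=\int_s^rB_n\Pi^\perp S_a\,dW_a$. The variable $\zeta_s$ takes values in the finite-dimensional space $\Pi\Xi$, and its moments are bounded in terms of $\Pi$. Let $\varrho\ge1$, and let $\mathcal N$ be a finite $\epsilon$-net of the ball of radius $\varrho$ in $\Pi\Xi$. By \eqref{size},
\[
|f^{\zeta_s}(Z_s)|\le\sum_{\zeta\in\mathcal N}|f^\zeta(Z_s)|+C(1+|X_s|_A)\big(\epsilon\varrho^3+\varrho^{-1}(1+|\zeta_s|)^4\big).
\]
Use \eqref{taylor}, and then let $\epsilon\to0$ and $\varrho\to\infty$. This gives
\begin{equation}\label{random}
\Eb|f^{\zeta_s}(Z_s)|=o(1).
\end{equation}

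We remove $k_s$ by semiconvexity at the \emph{end} point $Z_{s+\tau}$:
\[
\tau D^{\zeta_s}(Z_s)\ge v(Z_{s+\tau})-v(Z_s)-h\la p(Z_s),B_n\zeta_s\ra-\la p(Z_{s+\tau}),k_s\ra-C|k_s|^2.
\]
Here $\E[v(Z_{s+\tau})-v(Z_s)]=-\E\int_s^{s+\tau}q_r\,dr$, the next term is centered, and
\[
\E|k_s|^2\le C\tau^2+C\tau\|B_n\Pi^\perp\|_2^2.
\]
By \eqref{dz}, $\E|A_nX_r-b|=o(1)$ uniformly in $r\le3\delta$. Since $\E|N_r|_A^2\le C\tau$, It\^o's formula and \eqref{Lp} give
\[
\E\la p(Z_{s+\tau}),N_{s+\tau}\ra=\E\int_s^{s+\tau}\Tr\big(S_r^*\Pi^\perp\Gamma(Z_r)S_r\big)\,dr+O(\tau h).
\]
Moreover,
\[
\E\la\Gamma(Z_s)\zeta_s,\zeta_s\ra=\frac1\tau\E\int_s^{s+\tau}\Tr\big(S_rS_r^*\Pi\Gamma(Z_s)\Pi\big)\,dr,\qquad\|\Gamma-\Pi\Gamma\Pi\|_1\le2\|\Pi^\perp\Gamma\|_1.
\]
Insert these relations in $D^0=D^{\zeta_s}-\frac12\la\Gamma\zeta_s,\zeta_s\ra-f^{\zeta_s}$, and average over $s$. The times $r\in[2\delta,2\delta+\tau]$ in the term containing $\Gamma(Z_r)$ contribute $O(\tau/\delta)$. Using \eqref{random}, we obtain
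\[
\Eb D^0(Z_s)\ge-\Eb\,\frac1\tau\int_s^{s+\tau}\Lambda_{s,r}\,dr-C\,\Eb\|\Pi^\perp\Gamma(Z_s)\|_1-C\|B\Pi^\perp\|_2-o(1),
\]
where
\[
\Lambda_{s,r}:=\la F_r,p(Z_{s+\tau})\ra+\tfrac12\Tr\big(S_rS_r^*\Gamma(Z_s)\big)+q_r.
\]
By \eqref{pK} and \eqref{dz}, replacing $p(Z_{s+\tau})$ with $p(Z_s)$ changes $\E\Lambda_{s,r}$ by $o(1)$. Replacing the coefficients at $(Z_r,\alpha^*(Z_r))$ with those at $(Z_s,\alpha^*(Z_r))$ changes it by $O(h)$. Both errors are uniform in $s$ and $r$. After these replacements $\Lambda_{s,r}$ becomes
\[
\ell(Z_s,\alpha^*(Z_r))-\theta(Z_s)\le-\theta(Z_s).
\]
By \eqref{e3}, we conclude that
\begin{equation}\label{time}
\Eb D^0(Z_s)\ge\theta(z)-C\,\Eb\|\Pi^\perp\Gamma(Z_s)\|_1-C\|B\Pi^\perp\|_2-o(1).
\end{equation}

\emph{Step 4. Completion of the proof.}
By \eqref{pos}, $\|\Pi^\perp\widetilde\Gamma\|_1\le(\Tr\Pi^\perp\widetilde\Gamma\Pi^\perp)^{1/2}(\Tr\widetilde\Gamma)^{1/2}$. The Cauchy--Schwarz inequality and \eqref{e2} then give
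\[
\Eb\|\Pi^\perp\Gamma(Z_s)\|_1\le C\|\Pi^\perp\oG_\delta(z)\|_1^{1/2}+C\|B_n\Pi^\perp\|_2.
\]
By Lemma \ref{lem:conv}, $\frac12(D^\zeta(z)+D^{-\zeta}(z))\to\rho_\delta(\zeta)$ as $d_n(z)\to0$ with $\delta$ fixed. So \eqref{key} follows from \eqref{space} and \eqref{time}.
\end{proof}

\section{Classical solutions to HJB equations: existence}

We now state the main result of the paper.

\begin{theorem}\label{thm:exist}
Under Assumption \ref{hyp}, the value function $V$ belongs to $C^{1,2}_B$ and is a classical solution of \eqref{hjb}. For every $\hat z\in\cO$,
\begin{equation}\label{mainconv}
|\theta_n(z)-\partial_t^AV(\hat z)|+\|\Gamma_n(z)-\nabla_B^2V(\hat z)\|_1\to0\quad\text{as }d_n(z,\hat z)\to0.
\end{equation}
If $E=H$, then $\partial_tV$ also exists and is continuous on $\cO$, and $\partial_t^AV=\partial_tV+\la Ax,\nabla_EV\ra$.
\end{theorem}

Fix $\hat z\in\cO$, keep the notation of Section 4, and put $\hat p:=\nabla_EV(\hat z)$. From now on $\delta$ and $\sigma$ run through the set $\{4^{-i}:i\ge i_0\}$, with $i_0$ large.

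\begin{definition}
A pair $(\theta,\Gamma)\in\R\times\cS$ is called a subjet at $\hat z$ if
\[
\liminf_{\delta\to0}\rho_\delta(\zeta)\ge\theta+\tfrac12\la\Gamma\zeta,\zeta\ra\quad\text{for all }\zeta\in\Xi.
\]
It is called an exact subjet if in addition $\theta+\bH(\hat z,\hat p,\Gamma)=0$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $d_n(z_n)\to0$ along some sequence of indices. We show that a subsequence of $(\theta_n(z_n),\Gamma_n(z_n))$ converges to an exact subjet.

\emph{Step 1. Stabilization of the averages.}
Let $Z^n$ be the optimal diffusion of $v_n$ started at $z_n$, and put
\[
a_n(\delta):=\Tr\oG_\delta(z_n),\qquad e_n(\delta):=\E\int_\delta^{3\delta}\|M(Z^n_s)B_n\|_2^2\,ds.
\]
These numbers are bounded uniformly in $n$ and $\delta$. Passing to a subsequence, we assume that they converge to $a(\delta)$ and $e(\delta)$ for every $\delta$. The intervals $[\delta,3\delta]$ are disjoint, so $\sum_\delta e(\delta)\le C$ by \eqref{e1}. Hence $e(\delta)\to0$.

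For $\sigma<\delta$, let $y:=Z^n_\varsigma$, where $\varsigma$ is uniform on $[\sigma,2\sigma]$ and independent of $Z^n$. Then $\E\Gamma(y)=\oG_\sigma(z_n)$. By the Markov property, \eqref{e2} and \eqref{mono},
\begin{equation}\label{markov}
\|\E\oG_\delta(y)-\oG_\delta(z_n)\|_1\le C\frac\sigma\delta,\qquad\E\Tr\big(\Gamma(y)-\oG_\delta(y)\big)^-\le C(\delta+e_n(\delta))^{1/2}.
\end{equation}
By \eqref{neg},
\[
0\le\E\|\Gamma(y)-\oG_\delta(y)\|_1\le a_n(\sigma)-a_n(\delta)+C\frac\sigma\delta+C(\delta+e_n(\delta))^{1/2}.
\]
It follows that $\liminf_{\sigma\to0}a(\sigma)\ge\limsup_{\delta\to0}a(\delta)$, so $a(\delta)$ has a limit $a_0$. Choose $\sigma_i\to0$ and $n_i\to\infty$ with $a_{n_i}(\sigma_i)\to a_0$, and let $y_i$ be the corresponding random points. By \eqref{dz}, $d_{n_i}(y_i)\to0$ in probability. Moreover,
\begin{equation}\label{kappa}
\kappa(\delta):=\limsup_{i\to\infty}\E\|\Gamma(y_i)-\oG_\delta(y_i)\|_1\to0\quad\text{as }\delta\to0.
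\end{equation}

\emph{Step 2. The limit law is a point mass.}
The pairs $(\theta(y_i),\Gamma(y_i))$ are bounded in $L^2(\Omega;\R\times\cS)$. By \eqref{kappa} and Lemma \ref{lem:mono}, for each $\epsilon>0$ they eventually lie within $\epsilon$ of a fixed compact set with probability at least $1-\epsilon$. So their laws are tight. Passing to a subsequence, we assume that they converge to a law $\nu$.

Let $(\theta_*,\Gamma_*)$ be in the support of $\nu$, and let $\epsilon>0$. There is $c>0$ such that, for all large $i$,
\[
\mathbb P\big(|\theta(y_i)-\theta_*|+\|\Gamma(y_i)-\Gamma_*\|_1<\epsilon\big)\ge c.
\]
Let $\delta$ be so small that $\kappa(\delta)<c\epsilon/2$. By Markov's inequality, for large $i$ we can pick deterministic values $y_i'$ of $y_i$ such that $d_{n_i}(y_i')\to0$ and
\begin{equation}\label{good}
|\theta(y_i')-\theta_*|+\|\Gamma(y_i')-\Gamma_*\|_1<\epsilon,\qquad\|\oG_\delta(y_i')-\Gamma_*\|_1<2\epsilon.
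\end{equation}
Apply Theorem \ref{thm:key} at $y_i'$. Letting $i\to\infty$ and then $\delta\to0$, we get
\[
\liminf_{\delta\to0}\rho_\delta(\zeta)\ge\theta_*+\tfrac12\la\Gamma_*\zeta,\zeta\ra-\epsilon(1+|\zeta|^2)-C\big(\|\Pi^\perp\Gamma_*\|_1+2\epsilon\big)^{1/2}-C\|B\Pi^\perp\|_2.
\]
Letting $\epsilon\to0$ and $\Pi\uparrow I$ shows that $(\theta_*,\Gamma_*)$ is a subjet.

At $y_i'$ we have $\theta+\bH_{n_i}(y_i',p,\Gamma)=0$. The Hamiltonians are uniformly Lipschitz in $\Gamma\in\cS$, and $\bH$ depends on $p$ only through its projection onto $E$. By \eqref{good} and Lemmas \ref{lem:conv} and \ref{lem:first}, $|\theta_*+\bH(\hat z,\hat p,\Gamma_*)|\le C\epsilon$. So the subjet is exact. By Lemma \ref{lem:one} below there is at most one exact subjet. Therefore $\nu$ is the point mass at $(\theta_*,\Gamma_*)$, and
\begin{equation}\label{means}
\E\theta(y_i)\to\theta_*,\qquad\|\E\Gamma(y_i)-\Gamma_*\|_1\to0.
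\end{equation}

\emph{Step 3. Return to the starting points.}
Write $n=n_i$. By \eqref{e3} and \eqref{means}, $\theta_n(z_n)\to\theta_*$. By \eqref{markov}, \eqref{kappa} and \eqref{means}, $\limsup_i\|\oG_\delta(z_n)-\Gamma_*\|_1\le\kappa(\delta)$. Put $K_n:=\Gamma_n(z_n)-\Gamma_*$. By \eqref{mono},
\[
\limsup_{i\to\infty}\Tr K_n^-\le C(\delta+e(\delta))^{1/2}+\kappa(\delta)
\]
for every $\delta$, so $\Tr K_n^-\to0$. On the other hand, by ellipticity and \eqref{hjbn},
\[
\frac\lambda4\Tr K_n^+-\frac{L^2}2\Tr K_n^-\le-\theta_n(z_n)-\bH_n(z_n,p_n(z_n),\Gamma_*)\to-\theta_*-\bH(\hat z,\hat p,\Gamma_*)=0.
\]
Hence $\|K_n\|_1\to0$.

\emph{Step 4. Completion of the proof.}
We have shown that every $\hat z\in\cO$ has a unique exact subjet $(\theta_*(\hat z),\Gamma_*(\hat z))$, and that $(\theta_n(z),\Gamma_n(z))$ converges to it as $d_n(z,\hat z)\to0$. By Remark \ref{rem:cont}, $(\theta_*,\Gamma_*):\cO\to\R\times\cS$ is continuous. It satisfies the bound \eqref{e2}.

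Let $(t,x)\in\cO$ and $x_n:=I_nx$. Then
\begin{align*}
v_n(t+s,e^{sA_n}x_n)-v_n(t,x_n)&=\int_0^s\theta_n(t+r,e^{rA_n}x_n)\,dr,\\
B_n^*p_n(t,x_n+B_n\zeta)-B_n^*p_n(t,x_n)&=\int_0^1\Gamma_n(t,x_n+rB_n\zeta)\zeta\,dr.
\end{align*}
By \eqref{tk}, \eqref{Bn} and dominated convergence,
\begin{align*}
V(t+s,e^{sA}x)-V(t,x)&=\int_0^s\theta_*(t+r,e^{rA}x)\,dr,\\
B^*\nabla_EV(t,x+B\zeta)-B^*\nabla_EV(t,x)&=\int_0^1\Gamma_*(t,x+rB\zeta)\zeta\,dr.
\end{align*}
With Lemma \ref{lem:first}, this gives $V\in C_B^{1,2}$, $\partial_t^AV=\theta_*$ and $\nabla_B^2V=\Gamma_*$. The equation is the exactness of the subjet.

If $E=H$, then $\partial_tv_n(z)=\theta_n(z)-\la A_nx,p_n(z)\ra\to\theta_*(\hat z)-\la A\hat x,\hat p\ra$. The last assertion follows by integrating in $t$.
\end{proof}

It remains to prove that there is at most one exact subjet. We first bound Gaussian averages of $\rho_\delta$. Let $\gamma_\Pi$ denote a standard Gaussian vector in $\Pi\Xi$.

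\begin{lemma}\label{lem:upper}
For $u\in U$ and $S:=S(\hat z,u)$,
\[
\E\liminf_{\delta\to0}\rho_\delta(S\gamma_\Pi)+\la F(\hat z,u),\hat p\ra+q(\hat z,u)\le C\|BS\Pi^\perp\|_2^2.
\]
\end{lemma}

\begin{proof}
Let $X$ start at $\hat z$ with the constant control $u$, and let $\Delta W$ be the increment of $W$ over $[\hat t,\hat t+\tau]$. Put
\[
y:=\hat x_\delta+BS\Pi\Delta W,\qquad\xi:=\frac1\tau\int_{\hat t}^{\hat t+\tau}B\big(S(r,X(r),u)-S\big)\,dW(r).
\]
We have $e^{\tau A}\hat x=\hat x_\delta+o(\tau)$, $\|e^{rA}B-B\|_2\le Cr$ and $\E|X(r)-\hat x|^2\le C(r-\hat t)$. Therefore, in $L^2(\Omega;H)$,
\[
X(\hat t+\tau)=y+k+o(\tau),\qquad k:=\tau F(\hat z,u)+BS\Pi^\perp\Delta W+\tau\xi\in E.
\]
By \eqref{dpp}, the Lipschitz property of $V$ and \eqref{semi},
\begin{equation}\label{up}
V(\hat z)\ge\tau q(\hat z,u)+\E V(\hat t+\tau,y)+\E\la\nabla_EV(\hat t+\tau,y),k\ra-C\tau\|BS\Pi^\perp\|_2^2-o(\tau).
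\end{equation}
The variable $BS\Pi^\perp\Delta W$ is centered and independent of $y$. As $\delta\to0$, $y\to\hat x$ in $\DA$ in probability. So the bounded variables $\nabla_EV(\hat t+\tau,y)$ converge weakly to $\hat p$ in probability.

The variable $\xi$ is centered and bounded in $L^2$. Replacing $B$ by $B\Pi'$ in its definition changes it by at most $C\|B(\Pi')^\perp\|_2$ in $L^2$, and makes its values finite-dimensional. Hence $\E\la\nabla_EV(\hat t+\tau,y),\xi\ra\to0$.

By symmetry, $\E V(\hat t+\tau,y)-V(\hat z)=\tau\E\rho_\delta(S\gamma_\Pi)$. Finally, \eqref{e1}, \eqref{e2} and Lemma \ref{lem:conv} give $\rho_\delta(\zeta)\ge-C(1+|\zeta|^2)$. Divide \eqref{up} by $\tau$ and apply Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:one}
There is at most one exact subjet at $\hat z$.
\end{lemma}

\begin{proof}
Let $(\theta_1,\Gamma_1)$ and $(\theta_2,\Gamma_2)$ be exact subjets, and put $Q_i(\zeta):=\theta_i+\frac12\la\Gamma_i\zeta,\zeta\ra$. Then
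\[
\liminf_{\delta\to0}\rho_\delta\ge Q_1+(Q_2-Q_1)^+.
\]
Suppose that $m:=\la(\Gamma_2-\Gamma_1)e,e\ra>0$ for some unit vector $e$. Fix $u\in U$, and put $S:=S(\hat z,u)$ and $g:=S^*(SS^*)^{-1}e$. Then $Sg=e$ and $|g|^2\le1/\lambda$.

Let $\Pi\Xi$ contain $g$. Then $S\gamma_\Pi=\eta\,e/|g|+S\gamma'$, where $\eta$ is a standard normal variable and $\gamma'$ is an independent centered Gaussian vector with covariance at most $I$. Put $c:=|\theta_2-\theta_1|+\frac12L^2\|\Gamma_2-\Gamma_1\|_1$. Jensen's inequality, conditionally on $\eta$, gives
\[
\E(Q_2-Q_1)^+(S\gamma_\Pi)\ge\E\big(\tfrac12\lambda m\eta^2-c\big)^+=:c'>0.
\]
The number $c'$ depends neither on $u$ nor on $\Pi$. By Lemma \ref{lem:upper},
\[
\theta_1+\tfrac12\Tr(S\Pi S^*\Gamma_1)+c'+\la F(\hat z,u),\hat p\ra+q(\hat z,u)\le C\|BS\Pi^\perp\|_2^2.
\]
Let $\Pi\uparrow I$, and take the supremum over $u$. We get $\theta_1+\bH(\hat z,\hat p,\Gamma_1)\le-c'$, a contradiction. Thus $\Gamma_2\le\Gamma_1$. By symmetry $\Gamma_1=\Gamma_2$, and then $\theta_1=\theta_2$.
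\end{proof}

\section{Classical solutions to HJB equations: uniqueness}

\begin{theorem}\label{thm:unique}
Under Assumption \ref{hyp}, $V$ is the only classical solution of \eqref{hjb}. For $(t,x)\in\cO$, a control $u\in\mathcal U[t,T]$ is optimal if and only if, $ds\otimes d\mathbb P$-a.e., $u(s)$ attains the supremum in
\[
\bH\big(s,X(s),\nabla_EV(s,X(s)),\nabla_B^2V(s,X(s))\big).
\]
\end{theorem}

\begin{proof}
Let $w$ be a classical solution, and let $(t,x)\in\cO$. Since $\sup_u\ell_w(\cdot,u)=0$, Lemma \ref{lem:ito} gives $w(t,x)\ge V(t,x)$.

For the converse, take a partition $(t_k)$ of $[t,T]$ with mesh at most $\epsilon$. Define a control recursively: on $[t_k,t_{k+1})$ it equals the first $u_i$ with $\ell_w(t_k,X(t_k),u_i)>-\epsilon$. The sets
\[
\{e^{rA}y:\ r\le T,\ y\in\cK\}\subset\DA,\qquad\{e^{rA}B:\ r\le T\}\subset L_2(\Xi,\DA)
\]
are compact. So the laws of $X(s)$, over all times and all controls, are tight in $\DA$. Since $X(s)-e^{(s-r)A}X(r)$ is of order $\sqrt{s-r}$ in $L^2(\Omega;\DA)$, it follows that $|X(s)-X(r)|_A\to0$ in probability as $s-r\downarrow0$, uniformly in the control.

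The functions $\ell_w(\cdot,u)$, $u\in U$, are equicontinuous at each point of $\cO$, because $\cK$ is compact. Hence, for every $s<T$, $\ell_w(s,X(s),u(s))\to0$ in probability as $\epsilon\to0$. By Definition \ref{def:class} (iv) and Lemma \ref{lem:ito}, $J(t,x;u)\to w(t,x)$. Thus $w=V$ on $\cO$, and everywhere by continuity. The last assertion is Lemma \ref{lem:ito} for $w=V$.
\end{proof}

\begin{remark}\label{rem:weak}
The conditions involving $\DA$ can be exchanged for regularity in a weaker norm. Consider \eqref{state} with data $\bar B\in L_2(\Xi,H)$, $\bar F(t,Rx,u)$, $S(t,Rx,u)$, $q(t,Rx,u)$ and $\phi(Rx)$, and let $\bar V$ be its value function. Suppose that $\bar F$ takes values in a compact subset of the closure of $\bar B\Xi$, and satisfies the other conditions imposed on $F$ with $|\cdot|$ in place of $|\cdot|_A$. Let $S$, $q$ and $\phi$ be as before.

Then $RX$ solves \eqref{state} with $B=R\bar B$ and $F=R\bar F$, and Assumption \ref{hyp} holds. Since $R$ is an isometry of $H$ onto $\DA$, the function $\bar V(t,x)=V(t,Rx)$ is a classical solution on \emph{all} of $[0,T)\times H$. If $\bar B$ has dense range, then $\nabla\bar V(t,x)=R^*\nabla V(t,Rx)\in\mathcal D(A^*)$. In this case the equation holds at every point in the form used in \cite{tz}:
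\[
\partial_t\bar V+\la A^*\nabla\bar V,x\ra+\sup_{u\in U}\Big\{\la\bar F,\nabla\bar V\ra+\tfrac12\Tr[SS^*\nabla^2_{\bar B}\bar V]+q\Big\}=0.
\]
\end{remark}

\begin{example}[Pucci's equation]
Let $A=0$, $\Xi=H$ and $B=Q^{1/2}$, where $Q$ is any positive injective trace class operator. For $0<a<b$, let $U$ be the set of self-adjoint operators $S$ with $aI\le S\le bI$, with the strong operator topology. For every Lipschitz semiconvex $\phi$, the equation
\[
\partial_tV+\frac{b^2}2\Tr(\nabla_B^2V)^+-\frac{a^2}2\Tr(\nabla_B^2V)^-=0,\qquad V(T,\cdot)=\phi,
\]
has a unique classical solution on $[0,T)\times H$.
\end{example}

\begin{example}[Parabolic equation with white noise]\label{ex:heat}
Let $D\subset\R^d$ be a smooth bounded domain, $\Delta$ the Dirichlet Laplacian, and $H^s$ the associated Sobolev scale. Consider
\[
\partial_sy=\Delta y+f\big((Ky)(\xi),u(s,\xi)\big)+g\big((Ky)(\xi),u(s,\xi)\big)\dot W(s,\xi),\qquad\xi\in D,
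\]
where $\dot W$ is space-time white noise and $(Ky)(\xi):=\la y,k(\xi,\cdot)\ra$. The controls take values in $U=L^2(D;[0,1])$, so the noise intensity is controlled at each point of $D$. Assume that $f$ and $g$ are bounded with bounded derivatives up to order two, and that $\inf g>0$. Assume also that $\sup_\xi|k(\xi,\cdot)|_{H^s}<\infty$ for some $s>2+d/2$.

Take $H=H^{-s}$ and $\Xi=L^2(D)$. Let $B$ be the inclusion, and let $S$ be multiplication by $g$. The embedding $L^2(D)\subset\DA=H^{2-s}$ is Hilbert--Schmidt, so Assumption \ref{hyp} holds for all rewards on $H$ that satisfy (ii) and (iii). Consequently, for $t<T$, the restriction of $V(t,\cdot)$ to $L^2(D)$ is of class $C^2$ in the Fr\'echet sense. Its Hessian is of trace class, and is jointly continuous in the trace norm.
\end{example}

\begin{example}[Hyperbolic equation]
Replace $\partial_sy$ by $\partial_s^2y$ in Example \ref{ex:heat}. On $H=H^{1-s}\times H^{-s}$, the operator $A(y,y')=(y',\Delta y)$ is skew-adjoint. The drift and the noise act on the second component only, and $E=\{0\}\times H^{-s}$. The observation $Ky$ is a bounded linear function of $R(y,y')$ with values in $L^\infty(D)$. Remark \ref{rem:weak} therefore applies, for rewards of the form described there. The value function is a classical solution on $[0,T)\times H$, and is of class $C^2$ along $L^2(D)$ in the velocity variable.
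\end{example}

\begin{thebibliography}{99}

\bibitem{cs} Caffarelli, L. and Silvestre, L. (2010). On the Evans--Krylov theorem. \emph{Proc. Amer. Math. Soc.} \textbf{138} 263--265.

\bibitem{dz} Da Prato, G. and Zabczyk, J. (2002). \emph{Second Order Partial Differential Equations in Hilbert Spaces}. Cambridge Univ. Press.

\bibitem{dfs} de Feo, F., Federico, S. and \'Swi\c{e}ch, A. (2024). Optimal control of stochastic delay differential equations and applications to path-dependent financial and economic models. \emph{SIAM J. Control Optim.} \textbf{62} 1490--1520.

\bibitem{dsw} de Feo, F., \'Swi\c{e}ch, A. and Wessels, L. (2023). Stochastic optimal control in Hilbert spaces: $C^{1,1}$ regularity of the value function and optimal synthesis via viscosity solutions. arXiv:2310.03181.

\bibitem{ev82} Evans, L. C. (1982). Classical solutions of fully nonlinear, convex, second-order elliptic equations. \emph{Comm. Pure Appl. Math.} \textbf{35} 333--363.

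\bibitem{ev10} Evans, L. C. (2010). Adjoint and compensated compactness methods for Hamilton--Jacobi PDE. \emph{Arch. Ration. Mech. Anal.} \textbf{197} 1053--1088.

\bibitem{fgs} Fabbri, G., Gozzi, F. and \'Swi\c{e}ch, A. (2017). \emph{Stochastic Optimal Control in Infinite Dimension: Dynamic Programming and HJB Equations}. Springer.

\bibitem{gross} Gross, L. (1967). Potential theory on Hilbert space. \emph{J. Funct. Anal.} \textbf{1} 123--181.

\bibitem{kry80} Krylov, N. V. (1980). \emph{Controlled Diffusion Processes}. Springer, New York.

\bibitem{kry82} Krylov, N. V. (1982). Boundedly inhomogeneous elliptic and parabolic equations. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{46} 487--523.

\bibitem{kry87} Krylov, N. V. (1987). \emph{Nonlinear Elliptic and Parabolic Equations of the Second Order}. Reidel, Dordrecht.

\bibitem{ks} Krylov, N. V. and Safonov, M. V. (1980). A property of the solutions of parabolic equations with measurable coefficients. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{44} 161--175.

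\bibitem{lio1} Lions, P. L. (1988). Viscosity solutions of fully nonlinear second-order equations and optimal stochastic control in infinite dimensions. I. \emph{Acta Math.} \textbf{161} 243--278.

\bibitem{lio3} Lions, P. L. (1989). Viscosity solutions of fully nonlinear second-order equations and optimal stochastic control in infinite dimensions. III. \emph{J. Funct. Anal.} \textbf{86} 1--18.

\bibitem{pazy} Pazy, A. (1983). \emph{Semigroups of Linear Operators and Applications to Partial Differential Equations}. Springer, New York.

\bibitem{peng} Peng, S. (1990). A general stochastic maximum principle for optimal control problems. \emph{SIAM J. Control Optim.} \textbf{28} 966--979.

\bibitem{swi} \'Swi\c{e}ch, A. (1994). ``Unbounded'' second order partial differential equations in infinite-dimensional Hilbert spaces. \emph{Comm. Partial Differential Equations} \textbf{19} 1999--2036.

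\bibitem{st} \'Swi\c{e}ch, A. and Teixeira, E. V. (2009). Regularity for obstacle problems in infinite dimensional Hilbert spaces. \emph{Adv. Math.} \textbf{220} 964--983.

\bibitem{tz} Tang, S. and Zhou, J. (2024). Optimal control of unbounded functional stochastic evolution systems in Hilbert spaces: second-order path-dependent HJB equation. arXiv:2402.15998.

\bibitem{tz2} Tang, S. and Zhou, J. (2026). Optimal control of unbounded stochastic evolution systems in Hilbert spaces. arXiv:2602.07793.

\bibitem{yz} Yong, J. and Zhou, X. Y. (1999). \emph{Stochastic Controls: Hamiltonian Systems and HJB Equations}. Springer, New York.

\end{thebibliography}

\end{document}
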